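\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\renewcommand\ge{\geqslant}\renewcommand\le{\leqslant}
\renewcommand\phi{\varphi}
\newcommand\eps{\varepsilon}
\newcommand\Hen{\mathbf H}
\newcommand\Inf{\mathbf I}
\newcommand\Ex{\mathbb E}
\newcommand\one{\mathbf 1}
\newcommand\A{\mathcal A}
\newcommand\F{\mathcal F}
\newcommand\K{\mathcal K}
\newcommand\Y{\mathcal Y}
\newcommand\Z{\mathcal Z}
\newcommand\G{\Gamma_{\!N}}
\newcommand\Ga{\Gamma^*_{\!N}}
\newcommand\clGa{\overline{\Gamma}{}^*_{\!N}}
\newcommand\given{\mkern1.5mu|\mkern1.5mu}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\Bx{Box}

\title{The Size of the Entropy Region}
\author{Claude}
\date{Autonomous unpublished manuscript}

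\begin{document}

\begin{abstract}
The entropy region of $n$ random variables lies in the cone defined by the
Shannon inequalities, in a space of dimension $D=2^n-1$. For $n\ge4$
infinitely many further inequalities are needed to delimit it. We determine,
up to an absolute constant, how much all of these inequalities remove
together: the $D$-th root of the ratio of the two volumes is between
$1/2-o(1)$ and $10/11+o(1)$. The lower bound comes from a construction that
sets all $D$ entropies independently. It shows that if a box whose top
vertex is a symmetric polymatroid satisfies the Shannon inequalities, then,
after its sides are halved, it satisfies every information inequality. The
same construction provides doubly exponentially many entropic matroids and
ideal access structures. It also gives secret sharing schemes with
information ratio $4$ for every slice access structure, and with ratio
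$4n^2$ for almost all access structures.

\smallskip
\noindent{\bf AMS Classification Numbers:}
05B35; 52A38; 52B40; 94A17; 94A62
\end{abstract}

\maketitle

\section{Introduction}

Converse bounds in network coding \cite{yeung}, in secret sharing
\cite{csirmaz-share}, and in several other areas follow a common pattern.
The problem is translated into linear constraints on joint entropies, and
one shows that no random variables can meet them. In practice the entropies
are replaced by arbitrary solutions of the Shannon inequalities. It is a
basic question how much is lost by this replacement.

Let $N$ be a set of size $n$. The joint entropies of random variables indexed
by $N$ form a point in a space of dimension $D=2^n-1$, and these points make
up the \emph{entropy region} $\Ga$. It is contained in the \emph{Shannon
bound} $\G$, the polyhedral cone of polymatroids on $N$. Zhang and Yeung
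\cite{ZY} found the first information inequality that cuts into $\G$.
Many more followed \cite{DFZ}, and Mat\'u\v s \cite{M.inf} proved that
infinitely many are needed when $n\ge4$. Recently E.~P.~Csirmaz and
L.~Csirmaz \cite{CC} constructed infinite families on five variables and
investigated how they delimit a three-dimensional cross-section of the
region. An effective description for all $n$ is impossible, as membership in
the closure of $\Ga$ is undecidable \cite{yashfe}. One can still ask for the
\emph{size} of the region. For four variables this is the subject of the work
on the Ingleton score \cite{chang,entreg}.

Much less is known when $n$ grows. Beimel and Orlov \cite{BO}, and Mart\'\i
n, Padr\'o and Yang \cite{MPY}, exhibited polymatroids that satisfy all
inequalities with a bounded number of variables, but their estimates
deteriorate as this number increases. Inner bounds require constructions, and
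the most familiar source of constructions is scarce: there are doubly
exponentially many matroids on $N$, and at most $2^{n^3/4}$ of them are
representable when $n\ge12$ \cite{nelson}. These results leave open the
possibility that the entropy region is exponentially thin in most directions.

We prove that it is not. Cut both cones by the half-space where the average
entropy of the single variables is at most $1$, and let $\rho_n$ be the
$D$-th root of the ratio of the two volumes. This is the factor by which the
Shannon bound must be scaled to have the volume of the entropy region. We
show that
\begin{equation}\label{eq:rho}
    \frac12-o(1)\le\rho_n\le\frac{10}{11}+o(1).
\end{equation}
Thus all information inequalities together, known or unknown and on any
number of variables, shrink the Shannon bound by only a constant factor per
dimension, and they do shrink it by such a factor.

The lower bound follows from a more precise statement. For $1\le r\le n$ let
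$\F$ be an \emph{arbitrary} family of $r$-element subsets of $N$, and
consider the function
\begin{equation}\label{eq:basic}
    A\mapsto \gamma\min\{|A|,r\}-\one_\F(A).
\end{equation}
For $r<n$ the Shannon inequalities hold for every $\F$ exactly when
$\gamma\ge2$. We show that for $\gamma=4$ this function is a multiple of a
linearly representable polymatroid, whatever $n$, $r$ and $\F$ are. Sums of
such functions fill a full-dimensional box. This gives an explicit inner
bound for the entropy region, and a constraint on the coefficients of every
information inequality.

The construction has two parts. The first one evaluates an arbitrary Boolean
function by a single commutator in a very large space. The idea of such an
amortization is due to Potechin \cite{potechin}, for branching programs, and
to Applebaum and Arkis \cite{AA}, for conditional disclosure of secrets; the
use of commutators goes back to Barrington \cite{barrington}. In those works
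every input position has one label for each of its possible values. In a
polymatroid absent elements contribute nothing, and simulating their labels
costs a factor that grows with $r$ or $n$. The second part avoids this loss.
It reads the input set from a polynomial that vanishes at operator-valued
points, and it also determines the rank of every subset exactly. The upper
bound in (\ref{eq:rho}) uses the entropy method, in the spirit of the work of
Kozma, Meyerovitch, Peled and Samotij \cite{KMPS} on the metric polytope. It
also determines the volume radius of the Shannon bound asymptotically.

The construction has further applications. It provides $2^{2^{n/4-O(\log
n)}}$ entropic matroids on $n$ elements, each spanning an extremal ray of
$\G$, and a corresponding number of ideal access structures. In a
\emph{slice} access structure sets with more than $r$ elements are qualified,
sets with fewer elements are not, and the $r$-element sets are arbitrary. The
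first upper bound on their information ratio that does not depend on $n$ was
exponential in $r$ \cite{AA}; it was improved to $O(r^2)$ in \cite{ABFNP}. We
obtain the absolute constant $4$. An elementary reduction then gives ratio
$4n^2$ for almost all access structures. For comparison, the bound for almost
all access structures with short secrets is $2^{\tilde O(\sqrt n)}$
\cite{BF}. As in \cite{AA}, our schemes need extremely long secrets.

\smallskip

The paper is organized as follows. Section \ref{sec:prelim} fixes the
notation. Section \ref{sec:constr} describes the construction, and Section
\ref{sec:box} turns it into an inner bound. The estimates (\ref{eq:rho}) are
proved in Section \ref{sec:vol}. Section \ref{sec:appl} contains the
applications to matroids and secret sharing, and Section \ref{sec:final}
lists the problems that remain open.

\section{Preliminaries}\label{sec:prelim}

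Braces and union signs are omitted when convenient, so $Kab$ means
$K\cup\{a,b\}$. Logarithms are natural. Entropy and mutual information of
random variables are denoted by $\Hen$ and $\Inf$. Functions on the non-empty
subsets of $N$ are regarded as points of $\mathbb R^D$, and they take the
value $0$ on the empty set. We write $f(A\given B)=f(AB)-f(B)$ and
$$
   f(a,b\given K)=f(Ka)+f(Kb)-f(Kab)-f(K).
$$
The Shannon bound $\G$ is defined by the inequalities $f(i\given N-i)\ge0$
and $f(a,b\given K)\ge0$, where $a,b\notin K$ are different. Its elements
are the \emph{polymatroids}. The closure $\clGa$ of the entropy region is a
convex cone \cite{yeung}, whose elements are called \emph{almost entropic}.
Interior points of $\clGa$ are entropic \cite{M.two}, thus taking the closure
does not change volumes.

An \emph{information inequality} is a homogeneous linear inequality valid on
$\Ga$. The only non-Shannon inequality we need is that of Zhang and Yeung
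\cite{ZY}:
\begin{align}\label{eq:ZY}
  \Z(f)={}&3f(ab)+3f(ac)+3f(bc)+f(ad)+f(bd)\\
   &{}-2f(a)-2f(b)-f(c)-f(cd)-4f(abc)-f(abd)\ge0.\notag
\end{align}
It is the first member of the family in \cite{CC}, with $z=c$. By
conditioning and averaging, it remains valid when a set $K$ disjoint from
$abcd$ is added to every argument.

Let $\Omega$ be a finite-dimensional vector space, and let $x_i$, $i\in N$,
be linear maps defined on $\Omega$. The polymatroid \emph{represented} by
these maps is
$$
   f(A)=\dim\Omega-\dim{\textstyle\bigcap_{i\in A}}\ker x_i .
$$
We work over the rationals. Reduction modulo a large enough prime $p$ does
not change the ranks of finitely many given matrices. Evaluating the reduced
maps at a uniform random point shows that $(\log p)f$ is entropic, so $f$ is
almost entropic.

A function is \emph{symmetric} if its value depends on the size of the set
only. Put $u_r(A)=\min\{|A|,r\}$. Every symmetric function can be written
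uniquely as $f=\sum_{r=1}^n\sigma_ru_r$, where
\begin{equation}\label{eq:sigma}
   \sigma_r=f(a,b\given K)\mbox{ for }|K|=r-1,~r<n,
   \quad\mbox{and}\quad \sigma_n=f(i\given N-i).
\end{equation}
Such a function is a polymatroid if and only if all $\sigma_r$ are
non-negative, and its value on singletons is $\sum_r\sigma_r$. The
$r$-element subsets of $N$ form \emph{level} $r$. Finally, $\one_\F$ is the
indicator function of the family $\F$.

\section{The Construction}\label{sec:constr}

Throughout this section $1\le r\le n$, and $\F$ is a fixed family of
$r$-element subsets of $N$.

\subsection{A Commutator}

Let $G$ be the group of subsets of $N$ under symmetric difference, written
additively. Define $F:G\to\mathbb Z_2$ to be $0$ on $\F$ and $1$ elsewhere,
and put $F_x(y)=F(x+y)$. Let $V$ be the rational vector space with basis
$e_{x,u}$, where $x\in G$ and $u$ runs over the functions $G\to\mathbb Z_2$.
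Its dimension is denoted by $k$. For $A\in G$ define the operators
$$
   \tau_A\,e_{x,u}=e_{x+A,\,u},\qquad
   \phi\,e_{x,u}=(-1)^{u(x)}e_{x,u},\qquad
   \psi\,e_{x,u}=e_{x,\,u+F_x}.
$$
They are signed permutation matrices whose squares are the identity. The
operators $\tau_i$, $i\in N$, commute, and $\tau_A=\prod_{i\in A}\tau_i$.

\begin{lemma}\label{lemma:comm}
For every $A\subseteq N$ the product
$\psi\,\tau_A\,\phi\,\tau_A\,\psi\,\tau_A\,\phi\,\tau_A$ is the scalar
$(-1)^{F(A)}$.
\end{lemma}
\begin{proof}
The operator $\tau_A\phi\tau_A$ multiplies $e_{x,u}$ by $(-1)^{u(x+A)}$.
Next, $\psi$ replaces $u$ by $u+F_x$. Since $F_x(x+A)=F(A)$, the second
application of $\tau_A\phi\tau_A$ gives the sign $(-1)^{u(x+A)+F(A)}$. The
last $\psi$ restores $u$.
\end{proof}

\subsection{Reading a Set}

Each of the four occurrences of $\tau_A$ will be supplied by a polynomial.
Choose $3n$ different primes $\lambda_{ij}$ for $i\in N$ and $j=1,2,3$, and
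let $\lambda_{i4}=1/(\lambda_{i1}\lambda_{i2}\lambda_{i3})$. Put
$\lambda_j(A)=\prod_{i\in A}\lambda_{ij}$. By unique factorization,
\begin{equation}\label{eq:theta}
  \lambda_1(A_1)\lambda_2(A_2)\lambda_3(A_3)\lambda_4(A_4)=1
  \quad\mbox{if and only if}\quad A_1=A_2=A_3=A_4 .
\end{equation}
Define $T_{ij}=-\lambda_{ij}\tau_i$. We consider polynomials
$W(t)=\sum_{s=0}^r t^sw_s$ with coefficients $w_s\in V$. For an operator $T$
let $W(T)=\sum_sT^sw_s\in V$. The top and bottom coefficients are denoted by
$W^\top=w_r$ and $W^\bot=w_0$.

\begin{lemma}\label{lemma:layer}
Fix $j\le4$ and $A\subseteq N$, and let $\mathcal W$ be the space of
polynomials $W$ with $W(T_{ij})=0$ for all $i\in A$.
\begin{itemize}
\item[(i)] If $|A|>r$, then $\mathcal W=0$.
\item[(ii)] If $|A|=r$, then $W\mapsto W^\top$ is a bijection from
$\mathcal W$ to $V$, and $W^\bot=\lambda_j(A)\tau_AW^\top$ for all
$W\in\mathcal W$.
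\item[(iii)] If $|A|<r$, then $W\mapsto(W^\top,W^\bot)$ maps $\mathcal W$
onto $V^2$, and its kernel has dimension $(r-1-|A|)k$.
\end{itemize}
\end{lemma}
\begin{proof}
The commuting involutions $\tau_i$ have a common eigenbasis. In this basis
each coordinate of $W$ is an ordinary polynomial of degree at most $r$. It is
required to vanish at $|A|$ points of the form $\pm\lambda_{ij}$, which are
different and non-zero. Therefore $\mathcal W$ consists of the products
$\prod_{i\in A}(t-T_{ij})\cdot Q(t)$, where $Q$ has coefficients in $V$ and
degree at most $r-|A|$. For such a product $W^\top$ is the coefficient of
$t^{r-|A|}$ in $Q$, and $W^\bot=\lambda_j(A)\tau_AQ(0)$. The three statements
follow.
\end{proof}

\subsection{Closing the Cycle}

Let $g_1=g_3=\phi$ and $g_2=g_4=\psi$; these indices are taken modulo $4$.
The space $\Omega$ consists of the quadruples $(W_1,\dots,W_4)$ of
polynomials that satisfy the four \emph{links}
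\begin{equation}\label{eq:links}
    W_{j+1}^\top=g_jW_j^\bot,\qquad j=1,2,3,4 .
\end{equation}
The maps $x_{ij}=W_j(T_{ij})$ on $\Omega$ represent a polymatroid $h_\F$ on
the base set $N\times\{1,2,3,4\}$. The set $N\times\{j\}$ is its $j$-th
\emph{layer}. A subset of the base set is written as $(A_1,A_2,A_3,A_4)$,
listing its parts in the four layers.

\begin{theorem}\label{thm:constr}
All values of $h_\F$ are divisible by $k$, and
$$
   h_\F(A,A,A,A)=k\big(4u_r(A)-\one_\F(A)\big)
   \quad\mbox{for every }A\subseteq N.
$$
In particular, $4u_r-\one_\F$ is almost entropic.
\end{theorem}
\begin{proof}
Write $v_j=W_j^\top$; then the links say that $W_j^\bot=g_j^{-1}v_{j+1}$. By
Lemma \ref{lemma:layer}, the common kernel of the maps in $(A_1,\dots,A_4)$
has dimension
\begin{equation}\label{eq:kernel}
    k\sum_{j=1}^4\max\{r-1-|A_j|,\,0\}+\dim\mathcal S,
\end{equation}
where $\mathcal S$ is the space of those $(v_1,\dots,v_4)\in V^4$ for which
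\begin{equation}\label{eq:S}
\begin{array}{ll}
   v_j=v_{j+1}=0 & \mbox{whenever }|A_j|>r,\\[3pt]
   v_{j+1}=\lambda_j(A_j)\,g_j\tau_{A_j}v_j & \mbox{whenever }|A_j|=r.
\end{array}
\end{equation}
Taking all $A_j$ empty gives $\dim\Omega=4rk$.

Suppose first that $|A_j|\ne r$ for some $j$. The conditions of the second
kind in (\ref{eq:S}) split the cycle $v_1,\dots,v_4$ into paths, along which
the vectors determine each other bijectively. Each path contributes either
$0$ or $k$ to $\dim\mathcal S$.

Now suppose $|A_j|=r$ for all $j$. Then $\mathcal S$ is isomorphic to the
space of vectors fixed by $\theta g$, where $\theta$ is the product in
(\ref{eq:theta}) and
$$
   g=\psi\,\tau_{A_4}\,\phi\,\tau_{A_3}\,\psi\,\tau_{A_2}\,\phi\,\tau_{A_1}.
$$
The signed permutation matrix $g$ has finite order. If the sets $A_j$ are not
all equal, then $\theta$ is positive and differs from $1$, so $\mathcal S=0$.
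If all of them equal $A$, then $\theta g=(-1)^{F(A)}$ by Lemma
\ref{lemma:comm}, so $\dim\mathcal S=k\one_\F(A)$. This proves the
divisibility.

For the set $(A,A,A,A)$ the value of (\ref{eq:kernel}) is $4k(r-|A|)$ if
$|A|<r$, it is $k\one_\F(A)$ if $|A|=r$, and it is $0$ if $|A|>r$. Subtracting
from $4rk$ gives the stated formula. Consequently the maps
$x_i=(x_{i1},\dots,x_{i4})$ represent $k(4u_r-\one_\F)$.
\end{proof}

\section{Boxes in the Entropy Region}\label{sec:box}

Theorem \ref{thm:constr} changes the values on one level in an arbitrary
pattern, and leaves all other values fixed. Therefore the levels can be
combined freely.

\begin{definition}
For non-negative vectors $\sigma,\eps\in\mathbb R^n$ let $\Bx(\sigma,\eps)$
be the set of functions $\sum_r\sigma_ru_r-g$, where $0\le g(A)\le\eps_{|A|}$
for every non-empty $A\subseteq N$.
\end{definition}

\begin{theorem}\label{thm:box}
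\textup{(i)} $\Bx(\sigma,\eps)\subseteq\G$ if and only if
$\sigma_n\ge\eps_n$ and $\sigma_r\ge2\eps_r$ for all $r<n$.

\textup{(ii)} If $\Bx(\sigma,\eps)\subseteq\G$, then
$\Bx(\sigma,\eps/2)\subseteq\clGa$.
\end{theorem}
\begin{proof}
(i) Let $g$ be $\eps_r$ on level $r$ and zero elsewhere. By (\ref{eq:sigma}),
the function $\sum_s\sigma_su_s-g$ takes the value $\sigma_r-2\eps_r$ on
$(a,b\given K)$ for $|K|=r-1$ when $r<n$, and the value $\sigma_n-\eps_n$ on
$(i\given N-i)$ when $r=n$. So the conditions are necessary.

The vertices of the box are the sums
$\sum_r(\sigma_ru_r-\eps_r\one_{\F_r})$, where $\F_r$ is any family on level
$r$. For $r<n$, subtracting $\one_{\F_r}$ can decrease a basic Shannon
expression only if it is $(a,b\given K)$ with $|K|=r-1$. The decrease is at
most $2$, and $u_r$ has value $1$ on this expression. Thus $2u_r-\one_{\F_r}$
is a polymatroid. On the last level $u_n-\one_{\{N\}}=u_{n-1}$, where
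$u_0=0$. Under the stated conditions every vertex is a sum of polymatroids.

(ii) By (i) we have $\sigma_r\ge4(\eps_r/2)$ for $r<n$. Every vertex of
$\Bx(\sigma,\eps/2)$ is then a non-negative combination of the functions
$4u_r-\one_{\F_r}$ and $u_r$. These are almost entropic by Theorem
\ref{thm:constr} (for $u_r$ take the empty family), and $\clGa$ is a convex
cone.
\end{proof}

In particular, for \emph{every} function $g$ with values in $[0,1]$ the
function $4\sum_ru_r-g$ is almost entropic. The factor $1/2$ in (ii) cannot be
replaced by a number above $10/11$. Indeed, for $\F=\{ab,ac,bc,ad,bd\}$ we
have $\Z(\gamma u_2-\one_\F)=5\gamma-11$, which is negative when
$\gamma<11/5$.

The dual form of Theorem \ref{thm:constr} bounds the positive coefficients of
an information inequality by its values on the uniform matroids.

\begin{corollary}\label{corr:coeff}
If $\sum_Ac_Af(A)\ge0$ is an information inequality, then for every $r$
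$$
    \sum_{|A|=r}\max\{c_A,0\}\le4\sum_Ac_A\min\{|A|,r\}.
$$
\end{corollary}
\begin{proof}
Evaluate the inequality at $4u_r-\one_\F$, where $\F$ consists of the
$r$-element sets with positive coefficient.
\end{proof}

For consequences of the Shannon inequalities the same holds with $2$ in place
of $4$, while (\ref{eq:ZY}) requires $11/5$.

\section{How Large Is the Entropy Region?}\label{sec:vol}

For a cone $\K\subseteq\G$ let $\K^1$ be the set of those $f\in\K$ for which
$\sum_{i\in N}f(i)\le n$. Put $\beta_r=\binom nr/D$, so that
$\sum_{r=1}^n\beta_r=1$. We compare volumes to that of the box whose side in
direction $A$ is $\beta_{|A|}$:
$$
   \nu(\K)=\Big(\vol(\K^1)\Big/\prod_{A\ne\emptyset}\beta_{|A|}\Big)^{1/D}.
$$
The number $\rho_n$ in the Introduction is $\nu(\clGa)/\nu(\G)$. All
asymptotic statements refer to $n\to\infty$.

\begin{theorem}\label{thm:vol}
We have $\nu(\G)=\frac12+o(1)$ and $\frac14\le\nu(\clGa)\le\frac5{11}+o(1)$.
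Consequently,
$$
    \frac12-o(1)\le\rho_n\le\frac{10}{11}+o(1).
$$
\end{theorem}
\begin{proof}
Elements of $\Bx(\beta,\eps)$ are at most $1$ on singletons. By Theorem
\ref{thm:box}, $\Bx(\beta,\beta/2)\subseteq\G$ and
$\Bx(\beta,\beta/4)\subseteq\clGa$, which gives the two lower bounds. The
upper bounds are the two cases of Lemma \ref{lemma:upper} below.
\end{proof}

It follows that a uniform random polymatroid in $\G^1$ is entropic with
probability $2^{-\Theta(2^n)}$. It remains to prove the upper bounds. The
idea is that once a few coordinates of a random point are revealed, nearby
coordinates become almost independent. A linear inequality then limits the
total length of their ranges.

\subsection{The Upper Bound}

Fix $Q=abcd\subseteq N$. For a set $K$ disjoint from $Q$, let
$E_K(f)=\sum_{S\subseteq Q}c_Sf(KS)$ be one of the following expressions:
\begin{itemize}
\item[(a)] $f(a,b\given K)$, in which case put $P=2$ and $\mu=1$;
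\item[(b)] the expression (\ref{eq:ZY}) with $K$ added to every argument, in
which case put $P=11$ and $\mu=5$.
\end{itemize}
In both cases the positive coefficients add up to $P$, and the negative ones
to $-P$. On the symmetric function $\sum_r\sigma_ru_r$ the value of $E_K$ is
$\mu\sigma_{|K|+1}$ in case (a), and $\mu\sigma_{|K|+2}$ in case (b).

\begin{lemma}\label{lemma:upper}
Let $\K\subseteq\G$ be a closed convex cone with non-empty interior that is
invariant under the permutations of $N$. If all expressions $E_K$ are
non-negative on $\K$, then $\nu(\K)\le\mu/P+o(1)$.
\end{lemma}

We set up the proof first. Let $n$ be large, and put
$$
   M=\big\lceil e^{\log^3n}\big\rceil,\qquad L=\log(nM+1),\qquad
   \delta=L^{-2},\qquad s_r=\frac\mu P\,M\beta_r .
$$
Note that $L\sim\log^3n$ and $\sum_rs_r=M\mu/P$. Call a level $r$, and the
sets on it, \emph{central} if $|r-n/2|\le\sqrt n\log n$. Standard binomial
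estimates give $\beta_r\ge e^{-3\log^2n}$, and thus $s_r\ge n$, for central
$r$. They also show that the number of non-central sets is
$O(De^{-2\log^2n})$.

Choose $f$ uniformly from $\K^1$, and let $\xi_A=\lfloor Mf(A)\rfloor$. As
$0\le f(A)\le n$, each $\xi_A$ takes at most $e^L$ values. The differential
entropy of $f$ is $\log\vol(\K^1)$. Given $\xi$, the point $f$ lies in a cube
of side $1/M$, so
\begin{equation}\label{eq:volH}
    \log\vol(\K^1)\le\Hen(\xi)-D\log M .
\end{equation}
Rounding changes $E_K(Mf)$ by at most $P$; in particular,
$E_K(\xi)\ge-P$ always holds.

Independently of $f$, choose $t$ uniformly from $[\delta,2\delta]$, and
then a family $\Y$ that contains each non-empty subset of $N$
independently with probability $t$. Let $Y$ consist of $t$, $\Y$, and the
values $\xi_A$ for $A\in\Y$. The joint distribution is invariant under the
permutations of $N$. The next claim is a form of the pinning lemma
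\cite{montanari,RT}.

\begin{claim}\label{claim:pin}
Suppose $n/3\le|K|\le2n/3-4$, and let $A_1,\dots,A_{16}$ be the sets $KS$ for
$S\subseteq Q$. Then
$$
   \sum_{j=1}^{16}\Hen(\xi_{A_j}\given Y)
       -\Hen(\xi_{A_1},\dots,\xi_{A_{16}}\given Y)\le n^{-1+o(1)}.
$$
\end{claim}
\begin{proof}
Write $Y_t$ for $Y$ with a fixed value of $t$. For any $A$, differentiating
the product measure of $\Y$ gives
$$
   -\frac{d}{dt}\Hen(\xi_A\given Y_t)
      =\frac1{1-t}\sum_B\Inf(\xi_A;\xi_B\given Y_t).
$$
Integrating over $[\delta,2\delta]$ we get
$\sum_B\Inf(\xi_A;\xi_B\given Y)\le L/\delta$. Let $A$ and $B$ be two
different sets among the $A_j$. The orbit of $B$ under the permutations that
fix the set $A$ has at least $n/3$ members, and each of them contributes the
same amount to this sum. Thus $\Inf(\xi_A;\xi_B\given Y)\le3L/(\delta n)$.

Let $\mathcal B$ be a family of at most $14$ sets. Given $t$, the event
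$\mathcal B\subseteq\Y$ has probability at least $\delta^{14}$, and on this
event $\Y$ is distributed as $\Y\cup\mathcal B$. As mutual information is
non-negative,
$$
  \Inf(\xi_A;\xi_B\given Y,\xi_{\mathcal B})
     \le\delta^{-14}\,\Inf(\xi_A;\xi_B\given Y)\le3L\delta^{-15}/n .
$$
By the chain rule, the quantity in the claim is the sum of the $120$ terms
$\Inf(\xi_{A_j};\xi_{A_i}\given Y,\xi_{A_1},\dots,\xi_{A_{i-1}})$ with $i<j$.
Each of them has this form.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:upper}]
Given the value of $Y$, let $q_A^-$ be the smallest integer with
$\Pr(\xi_A\le q_A^-\given Y)\ge\delta$, and let $q_A^+$ be the largest integer
with $\Pr(\xi_A\ge q_A^+\given Y)\ge\delta$. We say that $\xi_A$ is \emph{in
range} if $q_A^-\le\xi_A\le q_A^+$; the conditional probability of this is at
least $1-2\delta$. Put $w_A=q_A^+-q_A^-$ and $\Lambda=L+1$, and note that
$\delta\Lambda=o(1)$. The main step is to prove that
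\begin{equation}\label{eq:widths}
   \sum_{A\text{ central}}\Ex\min\{w_A/s_{|A|},\,\Lambda\}\le(1+o(1))D .
\end{equation}

Let $K$ be as in Claim \ref{claim:pin}. Call a value of $Y$ \emph{bad for
$K$} if
$$
   \sum_{c_S>0}c_Sq^-_{KS}+\sum_{c_S<0}c_Sq^+_{KS}<-P .
$$
Consider the event that $\xi_{KS}\le q^-_{KS}$ whenever $c_S>0$, and
$\xi_{KS}\ge q^+_{KS}$ whenever $c_S<0$. For a bad value of $Y$ this event is
impossible, since $E_K(\xi)\ge-P$. Under the product of the $16$ conditional
marginals it has probability at least $\delta^{16}$. The Kullback--Leibler
divergence of the conditional joint distribution from this product is
therefore at least $-\log(1-\delta^{16})\ge\delta^{16}$. The expectation of
this divergence is the quantity in Claim \ref{claim:pin}. Hence $Y$ is bad for
$K$ with probability at most $\delta^{-16}n^{-1+o(1)}\le\delta$.

If $\xi_A$ is in range, define
$$
  y_A^-=\min\{\xi_A-q_A^-,\,\Lambda s_{|A|}\},\qquad
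  y_A^+=\min\{q_A^+-\xi_A,\,\Lambda s_{|A|}\};
$$
otherwise let both be zero. By symmetry their expectations depend on $r=|A|$
only; denote them by $e_r^-$ and $e_r^+$. Whenever $\xi_A$ is in range,
$y_A^-+y_A^+\ge\min\{w_A,\Lambda s_r\}$. Thus
\begin{equation}\label{eq:esum}
    e_r^-+e_r^+\ge(1-2\delta)\,\Ex\min\{w_A,\Lambda s_r\}.
\end{equation}
If $Y$ is not bad for $K$ and all $16$ variables $\xi_{KS}$ are in range, then
$$
    \sum_{c_S>0}c_Sy^-_{KS}+\sum_{c_S<0}|c_S|\,y^+_{KS}\le E_K(\xi)+P .
$$
These conditions fail with probability at most $33\delta$. When they fail,
the right-hand side is still non-negative, and the left-hand side is at most
$2P\Lambda(s_\kappa+\dots+s_{\kappa+4})$, where $\kappa=|K|$. Taking
expectations,
\begin{equation}\label{eq:onek}
   \sum_{c_S>0}c_Se^-_{\kappa+|S|}+\sum_{c_S<0}|c_S|\,e^+_{\kappa+|S|}
   \le M\,E_K(\Ex f)+2P+66P\delta\Lambda\sum_{j=0}^4s_{\kappa+j}.
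\end{equation}
Add up (\ref{eq:onek}) for all $\kappa$ such that one of
$\kappa,\dots,\kappa+4$ is central, using one set $K$ of each size. On the
left, both $e^-_r$ and $e^+_r$ get total coefficient $P$ for every central
$r$. On the right, $\Ex f$ is a symmetric polymatroid $\sum_r\sigma_ru_r$
with $\sum_r\sigma_r\le1$, so the terms $E_K(\Ex f)$ add up to at most $\mu$.
The remaining terms contribute $O(n)+O(\delta\Lambda M)=o(M)$. Therefore
$$
   \sum_{r\text{ central}}(e_r^-+e_r^+)\le(1+o(1))M\mu/P .
$$
Since $\binom nr/s_r=DP/(M\mu)$ for every $r$, this and (\ref{eq:esum}) give
(\ref{eq:widths}).

Next we bound the entropy. Let $A$ be central, and $s=s_{|A|}$. For every
value of $Y$, the entropy of the conditional distribution of $\xi_A$ is at
most
\begin{equation}\label{eq:oneA}
    \log s-1+\min\{w_A/s,\,\Lambda\}+o(1),
\end{equation}
with a uniform error term. Indeed, if $w_A/s\ge\Lambda$, then use the trivial
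bound $L$. Otherwise, distinguishing whether $\xi_A$ is in range gives the
bound $\log(w_A+1)+2\delta L+o(1)$. Here $\delta L=o(1)$, and
$\log(w_A+1)\le\log s-1+(w_A+1)/s$ with $s\ge n$. For a non-central $A$ we
use $\Hen(\xi_A\given Y)\le L\le\log s_{|A|}+O(n)$.

The revealed coordinates have entropy at most $2\delta DL=o(D)$ given $t$ and
$\Y$. Summing over $A$, and using (\ref{eq:widths}), (\ref{eq:oneA}), and the
fact that only $o(D/n)$ sets are non-central, we get
$$
   \Hen(\xi)\le2\delta DL+\sum_A\Hen(\xi_A\given Y)
      \le\sum_A\log s_{|A|}+o(D).
$$
By (\ref{eq:volH}) this means
$\log\vol(\K^1)\le\sum_A\log\beta_{|A|}+D\log(\mu/P)+o(D)$, which proves the
lemma.
\end{proof}

\section{Applications}\label{sec:appl}

An \emph{access structure} is an upward closed family of non-empty sets of
participants, called the qualified sets. A \emph{perfect secret sharing
scheme} distributes shares of a uniform secret so that qualified sets
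determine the secret, while the shares of any other set are independent of
it. The \emph{information ratio} of the scheme is the length of the longest
share divided by the length of the secret. An access structure is
\emph{ideal} if it has a scheme with ratio $1$.

\subsection{Entropic Matroids}

A matroid is called \emph{entropic} if a positive multiple of its rank
function is entropic. Representable matroids have this property, but they
form a vanishing fraction of the entropic ones.

\begin{theorem}\label{thm:matroids}
Let $m\ge2$, and put $C_m=2^{\binom m{\lfloor m/2\rfloor}}$. There are at
least $C_m$ connected entropic matroids on a given set of $4m$ elements.
Consequently, the Shannon bound on $4m$ elements has at least $C_m$ extremal
rays that contain a non-zero entropic point, and there are at least $C_m$
ideal access structures on $4m-1$ participants.
\end{theorem}
\begin{proof}
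Apply Section \ref{sec:constr} with $|N|=m$ and $r=\lfloor m/2\rfloor$. By
Theorem \ref{thm:constr} the polymatroid $h_\F/k$ is integer-valued, and it is
at most $1$ on singletons. So it is an entropic matroid, and it determines
$\F$.

Take $r+1$ elements from each of two consecutive layers. By
(\ref{eq:kernel}) and (\ref{eq:S}) their common kernel has dimension
$(2r-1)k$, and it does not change when any one of them is removed. These
$2r+2$ elements have rank $2r+1$, and therefore they form a circuit. Any two
elements from consecutive layers lie on such a circuit, so the matroid is
connected.

The rank function of a connected matroid spans an extremal ray of the cone of
polymatroids \cite{nguyen}. Fix one element as the secret, and give the other
variables to the participants. Every set of participants either determines
the secret or is independent of it, so this is an ideal scheme. The minimal
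qualified sets come from the circuits through the fixed element, and these
circuits determine a connected matroid \cite{lehman}. Different families $\F$
therefore give different access structures.
\end{proof}

Consider linear schemes in which the secret is a single field element and the
shares consist of $s$ field elements in total. The access structure of such a
scheme is determined by a representable matroid on $s+1$ elements and by the
owners of these elements. By the bound of \cite{nelson} quoted in the
Introduction, almost all ideal access structures in Theorem
\ref{thm:matroids} require $s\ge2^{m/3-O(\log m)}$, over every field.

\subsection{Slices and Almost All Access Structures}

For $1\le a\le b\le n$, an \emph{$[a,b]$-structure} is an access structure on
$N$ in which sets with fewer than $a$ elements are unqualified, and sets with
more than $b$ elements are qualified. Slices are the $[r,r]$-structures.

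\begin{theorem}\label{thm:ss}
Every $[a,b]$-structure on $n$ participants has a perfect scheme with
information ratio at most $4n^{b-a}$. In particular, every slice has a scheme
with ratio at most $4$.
\end{theorem}
\begin{proof}
We construct linear schemes that work over every sufficiently large prime
field, by induction on $b-a$.

Let $a=b=r$, and let $\F$ be the family of qualified $r$-element sets. Impose
only the first three links in (\ref{eq:links}), and choose
$(W_1,\dots,W_4)$ uniformly from the resulting space. The secret is the
defect of the fourth link,
$$
    z=W_1^\top-\psi W_4^\bot\in V,
$$
and participant $i$ gets $(x_{i1},\dots,x_{i4})\in V^4$. Restrict $z$ to the
subspace on which the shares of $A$ vanish. The set $A$ determines the secret
if this restriction is zero, and has no information on it if the restriction
is onto $V$. By Lemma \ref{lemma:layer} it is zero for $|A|>r$, and it is onto
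for $|A|<r$. For $|A|=r$ the vector $W_1^\top$ is arbitrary, and Lemma
\ref{lemma:comm} gives $z=(1-(-1)^{F(A)})W_1^\top$. This is zero when
$A\in\F$, and onto otherwise. All of these are rank conditions, so they hold
modulo every large prime.

Now let $\A$ be an $[a,b]$-structure with $a<b$. Let $\A'$ be the slice that
agrees with $\A$ on level $b$. For $j\in N$ let $\A_j$ be the
$[a,b-1]$-structure on $N-j$ whose qualified sets are those that belong to
$\A$ or have at least $b$ elements. By repeating schemes we can assume that
all of their secrets have the same length. Share the secret according to
$\A'$. Independently, split it by Shamir's scheme \cite{shamir} into pieces
$z_j$, $j\in N$, with threshold $n-b+1$, and share each $z_j$ according to
$\A_j$.

A set $A\in\A$ with $|A|\ge b$ is qualified in $\A'$. If $|A|<b$, then it
recovers $z_j$ for every $j\notin A$, which is enough. A set $B\notin\A$ has
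at most $b$ elements and is unqualified in $\A'$. The set $B-j$ is qualified
in $\A_j$ only if $|B|=b$ and $j\notin B$. So $B$ gets at most $n-b$ pieces,
and learns nothing about the secret. The ratio is at most
$4+(n-1)\cdot4(n-1)^{b-a-1}\le4n^{b-a}$.
\end{proof}

Korshunov \cite{korshunov} proved that all but a vanishing fraction of the
monotone Boolean functions of $n$ variables are constant zero below, and
constant one above, some three consecutive levels. In other words, almost all
access structures are $[a,a+2]$-structures for some $a$. This fact was first
applied to secret sharing by Beimel and Farr\`as \cite{BF}.

\begin{corollary}
Almost all access structures on $n$ participants have a perfect scheme with
information ratio at most $4n^2$. \qed
\end{corollary}

\section{Conclusions}\label{sec:final}

The entropy region has no effective description, but its size can be
determined up to a constant factor per dimension. By Theorem \ref{thm:vol},
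the volume radius of $\Ga$ is asymptotically at least one half, and at most
$10/11$, of that of the Shannon bound. Theorem \ref{thm:box} and Corollary
\ref{corr:coeff} restrict every information inequality, regardless of the
number of its variables and of the method used to prove it.

We have not determined the exact constants. It is open whether $\rho_n$
converges. The smallest $\gamma$ for which all functions (\ref{eq:basic}) are
almost entropic lies between $11/5$ and $4$. The lower bound uses only the
Zhang--Yeung inequality, and the upper bound uses only linear
representations, so there is room for improvement on both sides.

Our results do not settle the worst-case information ratio in secret sharing.
The lower bound $\Omega(n/\log n)$ of \cite{csirmaz-share} was recently
improved to $\Omega(n)$ \cite{williamson}, while the general upper bounds are
exponential. The boxes of Section \ref{sec:box} do not apply to this problem,
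because a perfect scheme must lie on a prescribed proper face of the Shannon
bound. A natural next question is whether the information ratio of
$[a,b]$-structures is bounded by a function of $b-a$ alone. A positive answer
would give a constant ratio for almost all access structures.

\end{document}
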